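\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathcal Z}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\SSS}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\spn}{\operatorname{span}}

\title{$\Z$-stability and the Rokhlin lemma for minimal actions}
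\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a minimal action of a locally finite group in which an involution acts freely, but has no open Rokhlin tower that is uniformly large in measure. The action has mean dimension zero and its crossed product is not $\Z$-stable. The obstruction to towers is a Borsuk--Ulam theorem for arbitrarily many involutions, with a dimension bound independent of their number. It persists in free extensions up to any prescribed finite scale.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
The passage from one trace to all traces is a recurring difficulty in the regularity theory of nuclear $C^*$-algebras. In \cite{TWW}, order zero maps which are large near a single extremal trace were patched into one which is uniformly tracially large, provided that the extreme tracial boundary is compact and finite dimensional. This gave $\Z$-stability from strict comparison for such algebras. The Toms--Winter conjecture, at which that work was aimed, has now been proved in full (\cite{O1}, and \cite{EHSSTW} together with \cite{Th}). It remains to decide when its equivalent conditions hold. For crossed products the expected answer is the following (see \cite{Ga} for a survey of the area).

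\begin{conjecture}[Phillips--Toms]\label{PT}
Let a countably infinite amenable group $G$ act freely and minimally on a compact metrisable space $X$. Then the radius of comparison of $C(X)\rtimes G$ is half the mean dimension of the action. In particular, $C(X)\rtimes G$ is $\Z$-stable when the mean dimension is zero.
\end{conjecture}

\noindent
This is known for the integers \cite{O2}. Elliott and Niu have proved it for actions with Cuntz comparison of open sets and the uniform Rokhlin property \cite{EN,Ni}. The latter asks for open towers with F\o lner shapes which are large for all invariant measures at once, and is the dynamical counterpart of a uniformly tracially large order zero map. Naryshkin showed that it holds for free minimal actions of groups with finite conjugacy classes, and asked whether it holds for free minimal actions of all amenable groups \cite{Na}.

The simplest instance of this question concerns a single involution $g\in G$ acting without fixed points. Is there an open set $U$, disjoint from $gU$, such that $U\cup gU$ has measure close to $1$ for every invariant measure? For one measure this is trivial. Without minimality there are obstructions to towers of Borsuk--Ulam type, going back to \cite{TTY} (see also \cite{Sh}). These work by excluding markers, that is, very sparse open sets meeting every orbit. A minimal topologically free action always has markers, so a different obstruction is needed. We provide one (Theorem \ref{T:Main}).

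\begin{theorem*}
For every $\eps>0$ there are a countable locally finite group $G$, an involution $g\in G$, and a minimal topologically free action of $G$ on a compact metrisable space $X$ such that:
\begin{enumerate}[(i)]
\item $g$ has no fixed points;
\item whenever $U\subset X$ is open and $U\cap gU=\emptyset$, there is an invariant probability measure $\mu$ with $\mu(U\cup gU)\leq\eps$;
\item the action has mean dimension zero, while $C(X)\rtimes G$ does not have strict comparison and is not $\Z$-stable.
\end{enumerate}
\end{theorem*}

This falls short of deciding Conjecture \ref{PT} or Naryshkin's question, because the action is not free. Part (iii) exploits the stabilisers and uses only the Chern class argument of Giol and Kerr \cite{GK}. The substance of the theorem is (ii): minimality, together with freeness of $g$, does not give a Rokhlin lemma for $g$. Freeness of the remaining group elements does not help at any scale determined by $X$ either. For every finite subgroup $F$ there is a free compact extension of $X$ in which each such $U\cup gU$ meets some $F$-orbit in a proportion at most $\eps$ (Theorem \ref{T:Free}).

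Let us outline the argument. Markers divide an orbit into $N$ classes, with $N$ as large as we please, and the conjugates of $g$ give one involution for each class. As $g$ is free and $X$ is compact, $X$ maps equivariantly to a sphere $S^k$, with $k$ fixed. So we need a Borsuk--Ulam theorem for $N$ involutions in which $k$ does not depend on $N$. Place a copy of $S^k$ on each edge of the Cayley graph of the group they generate. We show that, for suitable finite $2$-groups, every equivariant family of odd functions, one for each edge, has a common zero; $k=15$ suffices. If there were no zero, a certain cycle would bound. It cannot bound when the spheres are infinite dimensional, so we count the edges at which a bounding chain makes use of the difference between $S^k$ and $S^\infty$. By restricting attention to subgroups which reverse more and more edges, we halve this count repeatedly until it vanishes.

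The construction of $X$ combines those of \cite{GK} and of Joseph \cite{J}, who built minimal topologically free actions of amenable groups which are not essentially free. The proof of Lemma \ref{L:Depth} is a nerve argument of the kind used in homological stability \cite{MvdK}. Deducing Borsuk--Ulam theorems for free actions from the Segal conjecture, as we do for Theorem \ref{T:Free}, is an idea found in Bartsch's work \cite{Ba}.

Section \ref{Sect2} sets up the cohomology we use and proves two vanishing results. The Borsuk--Ulam theorem (Theorem \ref{T:BU}) occupies Section \ref{Sect3}. In Section \ref{Sect4} we build the minimal action and pass to its free extensions.

\section{Cohomology along a cofamily of subgroups}\label{Sect2}

\noindent
Chains, homology and cohomology have coefficients in $\FF$ unless otherwise stated. For a group $\Gamma$, let $\Phi(\Gamma)$ be the subgroup generated by squares, and note that $\Gamma'\leq\Gamma$ implies $\Phi(\Gamma')\leq\Phi(\Gamma)$. A \emph{character} is a homomorphism to $\FF$. The characters of a finite $2$-group $K$ form a vector space $\widehat K$, dual to $K/\Phi(K)$, and every proper subgroup of $K$ is annihilated by a nonzero character. For $I\subset\widehat K$, write $\ker I$ for the intersection of the kernels.

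A \emph{cofamily} is a set of subgroups which is closed under passing to larger subgroups. Let $\A$ be a conjugation invariant cofamily in a finite $2$-group $L$. In an $L$-CW complex $W$, the points with stabiliser in $\A$ form a subcomplex $W_\A$. For a pair $(W,W')$ we put
$$
H^*_L(W,W';\A)=H^*(W_\A/L,\,W'_\A/L).
$$
This is Bredon cohomology \cite{Br} with coefficients in the contravariant functor $M_\A$ on the orbit category which takes $L/K$ to $\FF$ for $K\in\A$, and to $0$ otherwise.

For $K\leq L$ and $\chi\in\widehat K$, let $S^\infty_\chi$ be the infinite sphere on which $K$ acts by $(-1)^\chi$. Let $T_K$ be the join of the $S^\infty_\chi$ over all $\chi\neq0$, and $CT_K$ its cone. A point of $T_K$ has a support $I\subset\widehat K\setminus\{0\}$, and its stabiliser is $\ker I$. The fixed set of a proper subgroup is contractible and that of $K$ is empty. For $K\in\A$ define
$$
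\depth_\A(K)=\inf\{s: H^s_K(CT_K,T_K;\A)\neq0\}.
$$
Depth allows us to test for vanishing one subgroup at a time.

\begin{lemma}\label{L:Local}
Let $(W,W')$ be an $L$-CW pair and $q\geq0$. Suppose that $t+\depth_\A(K)>q$ whenever $K\in\A$ and $H_t(W^K,W'^K)\neq0$. Then $H^q_L(W,W';\A)=0$.
\end{lemma}
\begin{proof}
The relative chains of the fixed sets form a complex of projective functors on the orbit category. This gives a spectral sequence with terms $\Ext^s(\underline H_t,M_\A)$ converging to $H^{s+t}_L(W,W';\A)$, where $\underline H_t(L/K)=H_t(W^K,W'^K)$. Filtering by the order of $K$, we may replace $\underline H_t$ by a functor concentrated on the conjugacy class of one subgroup $K$, that is, by a module over $\FF[N_L(K)/K]$. Resolving this module by free modules, it suffices to show that the free module $F_K$ of rank one has $\Ext^s(F_K,M_\A)=0$ for $s<\depth_\A(K)$ if $K\in\A$, and for all $s$ if $K\notin\A$.

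The homology functors of the pair $L\times_K(CT_K,T_K)$ are $F_K$ in degree $0$ and zero in other degrees. Hence
$$
\Ext^s(F_K,M_\A)=H^s_K(CT_K,T_K;\A).
$$
This settles the case $K\in\A$. If $K\notin\A$, then no subgroup of $K$ lies in $\A$ and the right hand side vanishes.
\end{proof}

The depth is large when there are many independent directions in which $K$ can be made smaller without leaving $\A$.

\begin{lemma}\label{L:Depth}
Let $K\in\A$ and let $\pi$ be a linear projection of $\widehat K$ onto a subspace $U$ of dimension $n$. Suppose that $\ker(I\cup I')\in\A$ whenever $I\subset\widehat K$ has $\ker I\in\A$ and $I'\subset U$ is linearly independent modulo $\spn\pi(I)$. Then $\depth_\A(K)\geq n$.
\end{lemma}
\begin{proof}
We may assume $n\geq1$. Put $\bar T=(T_K)_\A/K$. We must show that $\widetilde H_i(\bar T)=0$ for $i\leq n-2$. Taking $I=\emptyset$ shows that $\bar T$ is non-empty.

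Let $\Delta_I$ be the simplicial complex of subsets of $U$ which are independent modulo $\spn\pi(I)$, and write $\Delta=\Delta_\emptyset$. This is the independence complex of a matroid of rank at least $n-|I|$, so its reduced homology vanishes below degree $n-|I|-1$ (\cite{Bj}). Let $N\subset\bar T\times\Delta$ consist of the pairs $(y,w)$ with $w\in\Delta_I$, where $I$ is the support of $y$. It is a subcomplex, since supports shrink on passing to faces.

A cell of $\bar T$ with support $I$ has dimension at least $|I|-1$, and the fibre of $N$ over it is $\Delta_I$. Filtering by the skeleta of $\bar T$, we see that the mapping cone of $C_*(N)\to C_*(\bar T)$ has no homology below degree
$$
(|I|-1)+1+(n-|I|-1)=n-1.
$$
Thus $H_i(N)\to H_i(\bar T)$ is onto for $i\leq n-2$.

Fix base points $o_\chi\in S^\infty_\chi$. Given $(y,w)\in N$, choose a lift $\tilde y\in T_K$ of $y$ and consider the path
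$$
(1-t)\tilde y+t\sum_\chi w_\chi o_\chi,\qquad 0\leq t\leq1,
$$
in the join. The support $I'$ of $w$ is independent modulo the span of the support $I$ of $y$, so in particular it is disjoint from $I$. The path lies in $(T_K)_\A$ by hypothesis. Its image in $\bar T$ does not depend on the lift: for any $h\in K$ there is $h'\in K$ on which the characters in $I$ take the same values as on $h$, while those in $I'$ vanish. So $N\to\bar T$ factors through $\Delta$ up to homotopy. As $\widetilde H_i(\Delta)=0$ for $i\leq n-2$, the result follows.
\end{proof}

We shall need to let both the subcomplex and the cofamily vary over a parameter space. Fix a finite $2$-group $Q$, and let $D$ be the order complex of a poset on which $Q$ acts.

\begin{definition}\label{D:System}
A \emph{system} consists of a finite $Q$-poset $B$ with least element $0$ and, for each $b\in B$, a subcomplex $D_b\subset D$ and a cofamily $\A_b$ in $Q$. These are required to be equivariant and increasing in $b$, with $D_0=\emptyset$. A \emph{flag} is a chain $\sigma=(0=b_0<\dots<b_p)$ in $B$. We write $|\sigma|=p$, $D_\sigma=D_{b_p}$ and $\A_\sigma=\A_{b_p}$.
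\end{definition}

Consider the $Q$-invariant $\FF$-valued functions $f$ on pairs $(\sigma,\xi)$, where $\sigma$ is a flag and $\xi$ is a simplex of $D$, which vanish whenever $\xi\subset D_\sigma$. Grade these by $|\sigma|-\dim\xi$. They form a chain complex under
$$
(\partial f)(\sigma,\xi)=\sum_{\sigma'}f(\sigma',\xi)+\sum_{\xi'}f(\sigma,\xi'),
$$
where $\sigma'$ runs over the flags obtained by adding one element to $\sigma$, and $\xi'$ over the facets of $\xi$.

Call $f$ \emph{null} if it vanishes at every pair $(\sigma,\xi)$ whose stabiliser lies in $\A_\sigma$. The null functions form a subcomplex. Indeed, let $f$ be null and let $(\sigma,\xi)$ have stabiliser $K\in\A_\sigma$. The pairs $(\sigma,\xi')$ have stabiliser containing $K$, so $f$ vanishes on them. The flags $\sigma'$ not fixed by $K$ come in orbits of even size and contribute nothing. For the others $(\sigma',\xi)$ has stabiliser $K\in\A_{\sigma'}$, so $f$ vanishes there too.

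Let $\K$ be the quotient by the null functions. The indicator function $u$ of the pairs $((0),\xi)$ with $\xi$ a vertex is a cycle of degree $0$. We call the system \emph{soluble} if $u$ is a boundary in $\K$.

\begin{remark}\label{R:Push}
Let $(B',D'_b,\A'_b)$ and $(B,D_b,\A_b)$ be systems. Let $\pi:B'\to B$ be an equivariant order preserving map with $\pi^{-1}(0)=\{0\}$, such that $D_{\pi(b)}\subset D'_b$ and $\A_{\pi(b)}\subset\A'_b$ for all $b\in B'$. Summing over the flags which $\pi$ maps bijectively onto a given flag defines a chain map $\pi_*:\K'\to\K$ with $\pi_*u=u$. (It preserves null functions by the parity argument just given.) So solubility passes from the first system to the second.
\end{remark}

In particular one can always shrink the subcomplexes. The next lemma says when they can be enlarged.

\begin{lemma}\label{L:Enlarge}
Let $(B,D_b,\A_b)$ and $(B,D'_b,\A_b)$ be systems with $D_b\subset D'_b$. Suppose that every flag $\sigma$ with $|\sigma|\geq1$ satisfies
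$$
H^{|\sigma|-1}_L(D'_\sigma,D_\sigma;\A_\sigma)=0,
$$
where $L$ is the stabiliser of $\sigma$. If the first system is soluble, then so is the second.
\end{lemma}
\begin{proof}
The complex $\K'$ of the second system is a subcomplex of the complex $\K$ of the first. Filter $\K/\K'$ by $|\sigma|$. The graded pieces are sums, over orbits of flags, of the cochain complexes computing $H^*_L(D'_\sigma,D_\sigma;\A_\sigma)$, with $H^q$ placed in degree $|\sigma|-q$. Hence $H_1(\K/\K')=0$, and $H_0(\K')\to H_0(\K)$ is injective.
\end{proof}

\section{A Borsuk--Ulam theorem for many involutions}\label{Sect3}

\noindent
Let $Q$ be a finite $2$-group generated by involutions $g_1,\dots,g_N$. The set of oriented edges of its Cayley graph is $\widetilde E=Q\times\{1,\dots,N\}$. The group acts freely on the left, commuting with the \emph{reversal} $(q,i)\mapsto(qg_i,i)$. Let $E$ be the set of unoriented edges. The stabiliser of the edge $e$ represented by $(q,i)$ is $\{1,\gamma_e\}$, where $\gamma_e=qg_iq^{-1}$. For $K\leq Q$ put
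$$
O(K)=\{e\in E:\gamma_e\notin K\}.
$$
The $K$-orbits in $O(K)$ have size $|K|$, and the other $K$-orbits in $E$ have size $|K|/2$.

If $\Sigma$ is a space or poset with an involution, we write $\Sigma(Q)$ for the set of maps $\widetilde E\to\Sigma$ which intertwine reversal with this involution. This is a copy of $\Sigma^E$ carrying an action of $Q$. Spheres and Euclidean spaces are given the antipodal involution.

The groups we use depend on a sequence $(m_n)_{n\geq1}$ of positive integers. Put $N_n=m_1\cdots m_n$ and $r_n=n+N_n$, and let $Q_0=\mathbb Z/2$ with its one generator. Given $Q_{n-1}$, let $\Gamma_n$ be the free product of $m_n$ copies of $Q_{n-1}$, and set
$$
Q_n=\Gamma_n/\Phi^{r_n+1}(\Gamma_n).
$$
This is a finite $2$-group generated by $N_n$ involutions. As $\Phi^{r_n+1}(Q_{n-1})$ is trivial, the homomorphism $\Gamma_n\to Q_{n-1}$ which is the identity on each factor descends to $Q_n$. So the factors give embeddings $\iota_1,\dots,\iota_{m_n}:Q_{n-1}\to Q_n$.

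\begin{theorem}\label{T:BU}
Let $d\geq1$ and $k\geq4d+11$, and let $Q=Q_n$ for any $n$ and any sequence $(m_l)$. Then there is no $Q$-equivariant augmentation preserving chain map from the cellular chains of $S^k(Q)$ to those of the unit sphere of $\R^d(Q)$. In particular, every equivariant continuous map $S^k(Q)\to\R^d(Q)$ has a zero.
\end{theorem}

The second statement follows from the first by equivariant cellular approximation. For the rest of this section we fix $d$, $k$ and $Q=Q_n$ as in the theorem.

We begin with the group theory. Each coset $q\iota_i(Q_{n-1})$ spans a copy of the Cayley graph of $Q_{n-1}$, and we call its edge set an \emph{$(n-1)$-block}. Subdividing these in turn, we obtain a partition of $E$ into \emph{$l$-blocks} for each $l\leq n$, the only $n$-block being $E$. The stabiliser $L_b$ of an $l$-block $b$ is a copy of $Q_l$. It is generated by the $\gamma_e$ with $e\in b$, and has $N_l$ orbits of equal size in $b$. Say that an edge $e$ is \emph{good} for $K\leq Q$ if, for each $1\leq l\leq n$, the $l$-block $b$ containing $e$ satisfies $\Phi^{r_l}(L_b)\leq K$. The good edges form a $K$-invariant set.

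\begin{lemma}\label{L:Char}
Let $K\leq Q$ and let $e\notin O(K)$ be good for $K$. Then there is a character $\chi$ of $K$ such that, for $e'\notin O(K)$, we have $\chi(\gamma_{e'})=1$ if and only if $e'\in Ke$.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Let $\widetilde K$ be the preimage of $K$ in $\Gamma_n$. By the Kurosh subgroup theorem (\cite[\S I.5.5]{Se}), $\widetilde K$ is the free product of a free group and of one factor for each $K$-orbit of $(n-1)$-blocks. The factor for an orbit maps isomorphically onto $K\cap L_b$, for some block $b$ in that orbit. After translating $e$ by an element of $K$, we may assume that $e$ lies in one of these representative blocks $b$.

By induction $K\cap L_b$ has a character which, among the edges of $b\setminus O(K)$, singles out $(K\cap L_b)e=Ke\cap b$. Extend it to $\widetilde K$ by declaring it zero on the other free factors. Since $e$ is good, $\widetilde K$ contains $\Phi^{r_n}(\Gamma_n)$. So the extension vanishes on $\Phi^{r_n+1}(\Gamma_n)$ and descends to a character $\chi$ of $K$. Characters are conjugation invariant, so $\chi$ has the required property.
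\end{proof}

Define cofamilies $\PP_j$ by setting $\PP_j=\{Q\}$ for $j\leq0$, and for $j\geq1$,
$$
\PP_j=\{K:\ |O(K)|\leq2^j,\text{ and }\Phi(K^+)\leq K\text{ for some }K^+\in\PP_{j-1}\}.
$$
These are conjugation invariant and increase with $j$. A block can be subdivided only a bounded number of times before Lemma \ref{L:Char} ceases to apply to it. The next lemma shows that, for subgroups in $\PP_j$, this happens to few blocks.

\begin{lemma}\label{L:Bad}
If $K\in\PP_j$, then at most $2^j$ edges fail to be good for $K$.
\end{lemma}
\begin{proof}
Fix $1\leq l\leq n$. Iterating the definition gives $K^+\in\PP_{j-r_l}$ with $\Phi^{r_l}(K^+)\leq K$. If an $l$-block $b$ has $\Phi^{r_l}(L_b)\not\leq K$, then $L_b\not\leq K^+$. So $K^+\cap L_b$ lies in a subgroup of index two in $L_b$, which misses all conjugates of one of the generators. Thus at least $|b|/N_l$ edges of $b$ lie in $O(K^+)$. The total number of edges in such blocks is therefore at most
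$$
N_l|O(K^+)|\leq N_l2^{j-r_l}\leq2^{j-l}.
$$
Now sum over $l$.
\end{proof}

For $A\subset E$, let $K[A]$ be the subgroup generated by $K$ and the $\gamma_e$ with $e\in A$. For $j\geq0$ and $J,A\subset E$, define cofamilies
\begin{align*}
\B^j_J&=\{K:\ |O(K)\setminus J|\leq2^j,\text{ and }\Phi(K^+)\leq K\text{ for some }K^+\in\PP_j\},\\
\A^j_A&=\{K\in\B^j_A:\ K[A]\in\PP_j\}.
\end{align*}
They are equivariant and increasing in $J$ and $A$. We have
\begin{equation}\label{E:Incl}
\B^{j-1}_{A\cup S}\subset\A^j_A\qquad\text{whenever }j\geq1\text{ and }|S|\leq2^{j-1}.
\end{equation}
Indeed, if $K\in\B^{j-1}_{A\cup S}$, then $|O(K)\setminus A|\leq2^j$ and $\Phi(K^+)\leq K$ for some $K^+\in\PP_{j-1}$. Hence $K\in\B^j_A$. Since $O(K[A])\subset O(K)\setminus A$, we also have $K[A]\in\PP_j$.

\begin{lemma}\label{L:DepthA}
Suppose that $K\in\A^j_A$ leaves $A$ invariant and that $O(K)\cap A=\emptyset$. Then $K\in\PP_j$, and $\depth_{\A^j_A}(K)$ is at least the number of $K$-orbits of good edges in $A$.
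\end{lemma}
\begin{proof}
We have $K=K[A]\in\PP_j$. For each orbit $Ke$ of good edges in $A$, take a character $\chi_{Ke}$ from Lemma \ref{L:Char}. These are linearly independent. Let $U$ be their span, and define a projection onto $U$ by
$$
\pi(\chi)=\sum_{Ke}\chi(\gamma_e)\chi_{Ke}.
$$
We verify the hypothesis of Lemma \ref{L:Depth}. Suppose that $K'=\ker I$ lies in $\A^j_A$, let $I'\subset U$ be independent modulo $\spn\pi(I)$, and put $K''=\ker(I\cup I')$.

The characters in $U$ vanish on $\gamma_e$ for every $e\notin O(K)\cup A$. Therefore $O(K'')\setminus A=O(K')\setminus A$. As $\Phi(K)\leq K''$, this gives $K''\in\B^j_A$.

A character annihilating $K''[A]$ has the form $\chi+\chi'$ with $\chi\in\spn I$ and $\chi'\in\spn I'$, and it lies in the kernel of $\pi$. Hence $\chi'=\pi(\chi)$, which forces $\chi'=0$. So $K''[A]$ and $K'[A]$ are annihilated by the same characters of $K$. Both contain $\Phi(K)$, so $K''[A]=K'[A]\in\PP_j$. Thus $K''\in\A^j_A$.
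\end{proof}

We now introduce the spaces. Order $P=\mathbb Z$ by declaring $a<a'$ when $|a|<|a'|$, and give it the involution $a\mapsto-a$. Its order complex $|P|$ is the cone on $S^\infty=|P\setminus\{0\}|$, and the elements $\pm1,\dots,\pm(k+1)$ span $S^k$. Let $D$ be the order complex of $P(Q)$. It is a product of copies of $|P|$, with one coordinate $x_e$ for each edge. The conditions $x_e\in S^k$ and $x_e\in S^\infty$ define subcomplexes, and $S^k(Q)$ is the subcomplex on which $x_e\in S^k$ for all $e$.

Let $\Omega=\{0,\pm1\}^d(Q)$, with the product order. The order complex of $\Omega\setminus\{0\}$ triangulates the unit sphere of $\R^d(Q)$ for the supremum norm. For $j\geq0$ we define two systems, both ordered coordinatewise.

\begin{itemize}
\item The system $\SSS_j$ is indexed by pairs $(J,s)$ with $J\subset E$ and $s\in\Omega$. The cofamily is $\B^j_J$. The subcomplex, denoted $D^j_J$, consists of those $x$ such that $x_e\in S^k$ for some $e\in J$, or $x_e\in S^\infty$ for more than $2^{j-1}$ edges $e\in J$.
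\item The system $\TT_j$ is indexed by triples $(A,S,s)$ with $A,S\subset E$, $|S|\leq2^{j-1}$ and $s\in\Omega$. The cofamily is $\A^j_A$. The subcomplex, denoted $D_{A,S}$, consists of those $x$ such that $x_e\in S^\infty$ for some $e\in A$, or $x_e\in S^k$ for some $e\in S$.
\end{itemize}

\begin{lemma}\label{L:Start}
If there is a chain map as in Theorem \ref{T:BU}, then $\SSS_j$ is soluble whenever $2^{j-1}\geq|E|$.
\end{lemma}
\begin{proof}
By equivariant cellular approximation, we may assume that the chain map $\phi$ is defined with respect to the triangulations above. For a simplex $\xi$ of $D$, let $J(\xi)$ be the set of edges $e$ such that $\xi$ is not contained in $\{x_e\in S^k\}$. Let $C(\xi)$ be the order complex of the nonzero pairs $(J,s)$ with $J\subset J(\xi)$. This increases with $\xi$. If $\xi\subset S^k(Q)$, then $C(\xi)$ is the target sphere of $\phi$. Otherwise, the inequalities
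$$
(J,s)\leq(J(\xi),s)\geq(J(\xi),0)
$$
contract $C(\xi)$ equivariantly for the stabiliser of $\xi$, so its invariant augmented chains are acyclic. By induction on dimension, $\phi$ therefore extends to an equivariant augmentation preserving chain map on $D$, with $\phi(\xi)$ supported in $C(\xi)$.

For $|\sigma|=\dim\xi+1$, let $f(\sigma,\xi)$ be the coefficient of $\sigma\setminus\{0\}$ in $\phi(\xi)$. As $2^{j-1}\geq|E|$, the support condition shows that $f(\sigma,\xi)=0$ when $\xi\subset D_\sigma$. The equation $\partial f=u$ says precisely that $\phi$ is a chain map preserving the augmentation.
\end{proof}

The next step separates the edges at which we use $S^\infty$ from those at which we use $S^k$. This allows the cofamily to depend on the former alone.

\begin{lemma}\label{L:Separate}
If $\SSS_j$ is soluble, then so is $\TT_j$.
\end{lemma}
\begin{proof}
Let $\TT'_j$ be obtained from $\TT_j$ by using the larger cofamilies $\B^j_{A\cup S}$. By Remark \ref{R:Push}, it suffices to show that $\TT_j'$ is soluble. Since $D^j_{A\cup S}\subset D_{A,S}$, the map $\pi(A,S,s)=(A\cup S,s)$ induces a chain map $\pi_*$ from the complex of $\TT_j'$ to that of $\SSS_j$, preserving $u$. We claim that $\pi_*$ is a quasi-isomorphism.

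Filter both complexes by $\dim\xi$. This filtration is finite in each degree, so we may fix a simplex $\xi$, with stabiliser $K$ say, and work with the flags $\sigma$ for which $\xi\not\subset D_\sigma$. Let $J(\xi)$ be as in the previous proof, and let $I\subset J(\xi)$ be the set of edges $e$ such that $\xi$ is not contained in $\{x_e\in S^\infty\}$. For $\SSS_j$ the relevant flags are those in the poset
$$
B(\xi)=\{(J,s):J\subset J(\xi),\ |J\setminus I|\leq2^{j-1}\},
$$
and for $\TT'_j$ they are those in
$$
B'(\xi)=\{(A,S,s):A\subset I,\ S\subset J(\xi),\ |S|\leq2^{j-1}\}.
$$
The map $\iota(J,s)=(J\cap I,J\setminus I,s)$ is a section of $\pi:B'(\xi)\to B(\xi)$, and
$$
(A,S,s)\leq((A\cup S)\cap I,S,s)\geq\iota\pi(A,S,s).
$$
All these maps are order preserving and $K$-equivariant, and leave $A\cup S$ and $s$ unchanged. The associated prism operators give a $K$-equivariant chain homotopy from the identity to $\iota_*\pi_*$.

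It remains to check that $\iota_*$ and this homotopy preserve null functions. Both send a flag $\sigma$ to a sum of flags having the same cofamily as $\sigma$. By equivariance, they send the orbit sum of $\sigma$ to a transfer from the stabiliser $K_\sigma$ of $\sigma$ in $K$. Modulo $2$, such a transfer is a sum of orbit sums of flags with stabiliser conjugate into $K_\sigma$. If $K_\sigma$ is not in the cofamily, then neither are these stabilisers.
\end{proof}

Here is the halving step, and the only place where the size of $k$ matters.

\begin{lemma}\label{L:Halve}
If $j\geq1$ and $\TT_j$ is soluble, then so is $\SSS_{j-1}$.
\end{lemma}
\begin{proof}
Put $D'_{A,S}=D_{A,S}\cup D^{j-1}_{A\cup S}$. By \eqref{E:Incl} and Remark \ref{R:Push}, it suffices to show that $\TT_j$ remains soluble when $D_{A,S}$ is enlarged to $D'_{A,S}$. We use Lemmas \ref{L:Local} and \ref{L:Enlarge}. Let $\sigma$ be a flag with top element $(A,S,s)$. Let $K\in\A^j_A$ fix $\sigma$, and suppose that the $K$-fixed pair of $(D'_{A,S},D_{A,S})$ has nonzero homology in degree $t$. We must show that
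\begin{equation}\label{E:Goal}
t+\depth_{\A^j_A}(K)\geq|\sigma|.
\end{equation}

On $D^K$ the coordinates outside $O(K)$ are zero, so $D^K$ is a product of copies of $|P|$ indexed by the orbits in $O(K)$. Put $T_0=O(K)\cap(A\cup S)$. Filter the fixed pair according to the set $T$ of edges $e\in A\cup S$ with $x_e\in S^\infty$. The sets which occur are the $K$-invariant subsets of $T_0\setminus A$ with $|T|>2^{j-2}$. The subquotient for $T$ is a smash product, with a factor $S^\infty/S^k$ for each orbit in $T$, a factor $|P|/S^\infty$ for each orbit in $T_0\setminus T$, and a factor $|P|_+$ for each remaining orbit in $O(K)$. Since $|P|/S^\infty$ is contractible, only $T=T_0$ can contribute. It follows that $O(K)\cap A=\emptyset$ and that
\begin{equation}\label{E:t}
t=(k+1)\frac{|T_0|}{|K|}>(k+1)\frac{2^{j-2}}{|K|}\geq(d+3)\frac{2^j}{|K|}.
\end{equation}

By Lemma \ref{L:DepthA} we have $K\in\PP_j$. Orbits of edges have size at least $|K|/2$, so Lemmas \ref{L:Bad} and \ref{L:DepthA} give
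\begin{equation}\label{E:depth}
\depth_{\A^j_A}(K)\geq|A/K|-2\cdot\frac{2^j}{|K|}.
\end{equation}

Finally, every element of $\sigma$ is fixed by $K$. So each step in $\sigma$ adds at least one $K$-orbit to $A$, to $S$, or to the support of one of the $d$ coordinates of $s$. A $K$-fixed element of $\Omega$ is supported in $O(K)$, and $|O(K)|\leq2^j$. Also $|S/K|\leq2^j/|K|$. Hence
\begin{equation}\label{E:p}
|\sigma|\leq|A/K|+(1+d)\frac{2^j}{|K|}.
\end{equation}
Combining \eqref{E:t}, \eqref{E:depth} and \eqref{E:p} gives \eqref{E:Goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:BU}]
Suppose that the chain map exists. By Lemmas \ref{L:Start}, \ref{L:Separate} and \ref{L:Halve}, the system $\TT_0$ is soluble. In this system $S$ is always empty. We claim that it remains soluble when its subcomplex is enlarged to all of $D$ at every nonzero index.

Let $\sigma$ be a flag with top element $(A,\emptyset,s)\neq0$, and let $K\in\A^0_A$ fix $\sigma$. The fixed pair of $(D,D_{A,\emptyset})$ has a factor $(|P|,S^\infty)$, and so is acyclic, unless $O(K)\cap A=\emptyset$. In that case $K=K[A]=Q$. Then $s=0$ and $|\sigma|\leq|A/Q|$. Every edge is good for $Q$, so Lemma \ref{L:DepthA} gives $\depth_{\A^0_A}(Q)\geq|\sigma|$. The claim now follows from Lemmas \ref{L:Local} and \ref{L:Enlarge}.

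The complex of the enlarged system involves only the flag $(0)$, so it vanishes in degree $1$. But $u$ is not null, because the vertex $0$ of $D$ has stabiliser $Q\in\A^0_\emptyset$. This is a contradiction.
\end{proof}

\section{Minimal actions and their free extensions}\label{Sect4}

In this section we assemble the groups $Q_n$ into a minimal action. The freedom to choose the sequence $(m_n)$ is what lets us insert the extra orbits needed for minimality at a small cost in density. Fix $d\geq1$ and $0<\eps<1/3$, and put $k=4d+11$. Let $\Sigma=S^k\times(S^2)^3$, with the involution which is antipodal on the first factor and trivial on the second. (The second factor is used only for the statement about $\Z$-stability.) Fixing a base point in $(S^2)^3$, we regard $S^k(Q_n)$ as a subspace of $\Sigma(Q_n)$. Write $\widetilde E_n$ and $E_n$ for the edge sets of $Q_n$.

We inductively choose the integers $m_n$, finite free $Q_n$-sets $Z_n\supset\widetilde E_n$, and finite $2$-groups $F_0\leq F_1\leq\cdots$ with $F_0=\{1,g\}$, so that:
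\begin{enumerate}[(a)]
\item $F_n$ is a transitive group of permutations of $Z_n$ commuting with $Q_n$;
\item $g$ acts on $\widetilde E_n$ by reversal, and $|\widetilde E_n|>(1-\eps)|Z_n|$;
\item $a_n=|Z_n/Q_n|$ is a power of $2$, and $|F_n|\geq|Q_n|^{a_n}$.
\end{enumerate}
Along with these we define the compact $F_n$-spaces
$$
Y_n=(\Sigma(Q_n)\times Z_n)/Q_n,\qquad h[x,z]=[x,hz],
$$
and $F_n$-equivariant surjections $\rho_n:Y_{n+1}\to Y_n$. Each $Y_n$ is a disjoint union of $a_n$ copies of $\Sigma(Q_n)$, and we fix a metric on it.

Start with $Z_0=\widetilde E_0$, so that $Y_0=\Sigma$ through $[x,z]\mapsto x(z)$. Given stage $n$, choose a finite set $R_n\subset Y_n$ whose image in $Y_l$ is $1/(n+1)$-dense for each $l\leq n$. With $m=m_{n+1}$ still to be specified, put
\begin{equation}\label{E:Z}
Z_{n+1}=\bigsqcup_{i=1}^m\big(Q_{n+1}\times_{\iota_i}Z_n\big)\ \sqcup\ \big(Q_{n+1}\times F_n\times R_n\big).
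\end{equation}
We call the last piece the \emph{frozen} part. The sets $Q_{n+1}\times_{\iota_i}\widetilde E_n$ together make up $\widetilde E_{n+1}$. The group $F_n$ acts faithfully on $Z_{n+1}$, through $Z_n$ on the first $m$ pieces and by left translation on the frozen part.

We have $a_{n+1}=ma_n+|F_n||R_n|$, and $a_n$ divides $|F_n|$ by (a). So we can choose $m$ so large that (b) holds at stage $n+1$, and such that $a_{n+1}$ is a power of $2$. The group of all permutations of $Z_{n+1}$ commuting with $Q_{n+1}$ is $Q_{n+1}\wr\mathrm{Sym}(a_{n+1})$. Let $F_{n+1}$ be a Sylow $2$-subgroup of it containing $F_n$. This is transitive because $|Z_{n+1}|$ is a power of $2$, and it contains the normal $2$-subgroup $Q_{n+1}^{a_{n+1}}$. Thus (a) and (c) hold.

For $z\in Z_n$ let $z^{(i)}$ be the point $[1,z]$ in the $i$-th piece of \eqref{E:Z}. For $x\in\Sigma(Q_{n+1})$ define $x_i\in\Sigma(Q_n)$ by $x_i(z)=x(z^{(i)})$. Set
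$$
\rho_n[x,z^{(i)}]=[x_i,z],\qquad\rho_n[x,(q,h,y)]=hy.
$$
This is well defined, continuous and $F_n$-equivariant. The homomorphism $Q_{n+1}\to Q_n$ which inverts every $\iota_i$ induces a map $\varphi:\widetilde E_{n+1}\to\widetilde E_n$, and $[x,z]\mapsto[x\circ\varphi,z^{(1)}]$ is an $F_n$-equivariant continuous section of $\rho_n$. This completes the induction.

Let $G=\bigcup_nF_n$, acting on $X=\varprojlim Y_n$. Composing the sections gives $F_n$-equivariant continuous sections $j_n:Y_n\to X$ of the projections.

\begin{lemma}\label{L:Min}
The action of $G$ on $X$ is minimal and topologically free, and has mean dimension zero. The involution $g$ has no fixed points.
\end{lemma}
\begin{proof}
By transitivity, every $F_{n+1}$-orbit in $Y_{n+1}$ contains a point over each element of $R_n$. So every $G$-orbit in $X$ is dense. The points of $X$ lying over the frozen part of $Y_{l+1}$ form an open set on which $F_l$ acts freely, and the union of these sets over $l\geq n$ is dense for each $n$. This gives topological freeness. The projection $X\to Y_0\to S^k$ is $g$-equivariant, so $g$ has no fixed points.

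A finite open cover of $X$ is refined by a cover pulled back from $Y_n$ for all large $n$, and then so is the join of its $F_n$-translates. The subgroups $F_n$ form a F\o lner sequence, and by (c),
$$
\frac{\dim Y_n}{|F_n|}\leq\frac{(k+6)a_n|Q_n|}{|Q_n|^{a_n}}\longrightarrow0.
$$
Hence the mean dimension is zero.
\end{proof}

We can now prove the theorem from the introduction, in a slightly stronger form.

\begin{theorem}\label{T:Main}
The minimal topologically free action of the locally finite group $G$ on $X$ has the following properties.
\begin{enumerate}[(i)]
\item The involution $g$ has no fixed points.
\item For every continuous $f:X\to\R^d$, there is a $G$-invariant probability measure $\mu$ with
$$
\mu(\{y\in X:f(gy)=f(y)\})\geq1-\eps.
$$
In particular, for every open set $U$ with $U\cap gU=\emptyset$, there is such a measure with $\mu(U\cup gU)\leq\eps$.
\item The mean dimension is zero, but the simple nuclear $C^*$-algebra $A=C(X)\rtimes G$ does not have strict comparison and is not $\Z$-stable.
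\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) is in Lemma \ref{L:Min}. For (ii), fix $n$. To $x\in S^k(Q_n)$ assign the function
$$
z\longmapsto f(j_n[x,z])-f(j_n[x,gz]),\qquad z\in\widetilde E_n.
$$
This defines a $Q_n$-equivariant continuous map $S^k(Q_n)\to\R^d(Q_n)$, which has a zero $x$ by Theorem \ref{T:BU}. Let $\mu_n$ be the average of the point masses at $j_n[x,z]$ over $z\in Z_n$. It is $F_n$-invariant, and by (b) it gives mass at least $1-\eps$ to the closed set $\{f\circ g=f\}$. Any weak$^*$ limit point of $(\mu_n)$ is as required. For the last assertion, take $f$ to be nonzero exactly on $U$.

For (iii), $A$ is nuclear as $G$ is amenable, and simple by \cite{AS}. Let $p\in M_6(C(Y_0))\subset M_6(A)$ be the projection onto the sum of the Hopf line bundles over the three copies of $S^2$. It has trace $3$ for every tracial state. If $A$ had strict comparison, then $1\oplus1$ would be subequivalent to $p$ over $A$, and hence over $C(Y_n)\rtimes F_n$ for some $n$.

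Each $x\in\Sigma(Q_n)$ gives a representation of $C(Y_n)\rtimes F_n$ on $\ell^2(Z_n)$, in which $F_n$ permutes the basis and functions act diagonally through their values at the points $[x,z]$. These depend continuously on $x$. By induction on $n$, the image of $[x,z]$ in $Y_0=\Sigma$ is $x(z)$ when $z\in\widetilde E_n$, and is independent of $x$ otherwise. So over $((S^2)^3)^{E_n}$ the projection $p$ determines a bundle of rank $3|Z_n|$. It is the sum of a trivial bundle and of two copies of the Hopf bundle from each of the $3|E_n|$ spheres, so its integral Chern class $c_{3|E_n|}$ is nonzero. On the other hand, it has a trivial subbundle of rank $2|Z_n|$, whose complement has rank $|Z_n|$. This is impossible, since $|Z_n|<3|E_n|$ by (b). Thus strict comparison fails, and so does $\Z$-stability by \cite{R}.
\end{proof}

Part (ii) can be phrased in the language of \cite{TWW}. Write $A_\infty=\ell^\infty(A)/c_0(A)$, and $T_\infty(A)$ for the traces on it which are limits of sequences of traces on $A$. Let $u_g\in A$ be the unitary implementing $g$.

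\begin{corollary}
If $a\in C(X)_\infty$ is a positive contraction orthogonal to $u_gau_g^*$, then $\tau(a+u_gau_g^*)\leq\eps$ for some $\tau\in T_\infty(A)$. So no uniformly tracially large order zero map $M_2\to A_\infty$ has diagonal entries of the form $a$ and $u_gau_g^*$.
\end{corollary}
\begin{proof}
Lift $a$ to positive contractions $a_n\in C(X)$, and note that $\delta_n=\|\min(a_n,a_n\circ g)\|$ tends to $0$. Take the measure $\mu_n$ given by Theorem \ref{T:Main}(ii) for $a_n$. Then $\int(a_n+a_n\circ g)\,d\mu_n\leq\eps+2\delta_n$, and each $\mu_n$ induces a trace on $A$.
\end{proof}

We finish with free extensions. Let $\Lambda$ be a finite group, $T$ a finite $\Lambda$-CW complex and $V$ a real representation. Write $\pi^V_\Lambda(T)$ for the group of equivariant stable maps $T_+\to S^V$, and $a_V$ for the Euler class, given by $T_+\to S^0\subset S^V$. This class vanishes if there is a nowhere zero equivariant map $T\to V$. We use the following consequence of Carlsson's proof of the Segal conjecture, in the form given in \cite{C,AHJM}:
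\begin{quote}
If an element of $\pi^V_\Lambda(T)$ pulls back to zero on $T\times B$ for every finite free $\Lambda$-CW complex $B$, then it lies in $I\cdot\pi^V_\Lambda(T)$, where $I$ is the augmentation ideal of the Burnside ring.
\end{quote}

\begin{theorem}\label{T:Free}
For every finite subgroup $F\leq G$ there is a free action of $G$ on a compact metrisable space $W$ with the following property. For every continuous $f:X\times W\to\R^d$, there is $y\in X\times W$ such that $f(ghy)=f(hy)$ for at least $(1-\eps)|F|$ elements $h\in F$.
\end{theorem}
\begin{proof}
An $F_n$-orbit is a union of $F$-orbits once $F\leq F_n$, so we may assume that $F=F_n$. Fix $z_0\in Z_n$ and let $\Lambda\leq F_n$ be the stabiliser of the set $Q_nz_0$. The equation $\lambda z_0=c(\lambda)^{-1}z_0$ defines a homomorphism $c:\Lambda\to Q_n$, which is onto by (a). Let $\Lambda_0$ be its kernel, and let $\Lambda$ act on $T=S^k(Q_n)$ through $c$. Then $x\mapsto j_n[x,z_0]$ is a $\Lambda$-map $T\to X$.

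Put $H=\{h\in F_n:hz_0\in\widetilde E_n\}$, so that $|H|>(1-\eps)|F_n|$. Let $V$ be the space of functions $v:H\to\R^d$ with $v(gh)=-v(h)$, on which $\Lambda$ acts by $(\lambda v)(h)=v(h\lambda)$. The map $h\mapsto hz_0$ identifies $V^{\Lambda_0}$ with $\R^d(Q_n)$, equivariantly for $Q_n$.

We claim that $a_V\notin I\cdot\pi^V_\Lambda(T)$. The Hurewicz map to Bredon cohomology with constant coefficients $\FF$ takes values in the group of equivariant chain homotopy classes of maps $C_*(T)\to\widetilde C_*(S^V)$ (see \cite{May}). A finite $\Lambda$-set acts on this group as multiplication by its cardinality, so $I$ acts as zero. If the claim were false, the image of $a_V$ would therefore be null homotopic. Since $\widetilde C_*(S^V)$ is the cone of the augmentation of the unit sphere $S(V)$, a null homotopy is an equivariant augmentation preserving chain map $C_*(T)\to C_*(S(V))$. As $\Lambda_0$ acts trivially on $T$, this map takes values in $\Lambda_0$-invariant chains. As $\Lambda_0$ is a $2$-group, discarding the cells which it does not fix is an augmentation preserving chain map on such chains. We obtain a chain map $C_*(T)\to C_*(S(V^{\Lambda_0}))$ contradicting Theorem \ref{T:BU}. This proves the claim.

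Hence there is a finite free $\Lambda$-CW complex $B$ such that every $\Lambda$-map $T\times B\to V$ has a zero. For each $l$ choose a finite free $F_l$-complex $B_l$ which is $(\dim B)$-connected, for example an iterated join of copies of $F_l$. Let $W$ be the product over $l$ of the coinduced $G$-spaces $\mathrm{Map}_{F_l}(G,B_l)$. It is compact, metrisable and $(\dim B)$-connected, and $G$ acts on it freely. By obstruction theory there is a $\Lambda$-map $B\to W$, and so a $\Lambda$-map $\theta:T\times B\to X\times W$. Given $f$, the formula
$$
w\longmapsto\big(f(h\theta(w))-f(gh\theta(w))\big)_{h\in H}
$$
defines a $\Lambda$-map $T\times B\to V$. Take $y=\theta(w)$, where $w$ is a zero.
\end{proof}

\begin{remark}
Apply Theorem \ref{T:Free} to each $F_n$ and take the disjoint union of the spaces $X\times W$. This gives a \emph{free} action of $G$ on a locally compact metrisable extension of the minimal system $X$, in which $U\cup gU$ has lower Banach density at most $\eps$ for every open set $U$ disjoint from $gU$. The Segal conjecture gives no bound on the dimension of $B$ as $n$ grows, and this is why we do not obtain a single compact free example.
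\end{remark}

\end{document}
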